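\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mypara}[1]{\medskip \noindent {\bf #1}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ball}{\mathrm{Ball}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}
\title{A Constant Flow-Cut Gap for Uniform Demands\\ in Planar and Minor-Free Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multicommodity flow-cut gap in directed graphs when the demands are uniform or, more generally, of the product form $\pi(u)\pi(v)$. For uniform demands the worst-case gap is $\Theta(\log n)$ \cite{LR99}. Klein, Plotkin and Rao \cite{KPR93} proved that it is a constant in \emph{undirected} graphs that exclude a fixed minor. For digraphs, a constant bound was known in the series-parallel and bounded-pathwidth cases \cite{SSS19}. For planar digraphs, nothing better than the general $O(\log n)$ bound was known.

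We prove that the gap is $O(\log h)$ in every digraph whose underlying graph has no $K_h$ minor, with capacities on the edges or on the vertices. The dependence on $h$ is optimal, and the cut can be found in polynomial time. The core of the proof is a dichotomy: either two large vertex sets are far apart, or many pairs have short routes through a single junction vertex. It adapts the junction argument that Chekuri and Jain \cite{CJ24} developed for Directed Steiner Forest. We also show that the classical proof method is unavailable here, since low-diameter decompositions of digraphs of treewidth four can require loss $\Omega(\log n/\log\log n)$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Approximate max-flow min-cut theorems are a basic tool for graph partitioning, routing, and divide-and-conquer algorithms. Many of these applications need only \emph{product demands}. The input is a digraph $G=(V,E)$ with capacities $c:E\to\mathbb{R}_{\ge 0}$ and weights $\pi:V\to\mathbb{R}_{\ge0}$, with at least two vertices of positive weight. Every ordered pair $(u,v)$ has demand $\pi(u)\pi(v)$. When all weights are equal, the demands are called \emph{uniform}. Let $\lambda^*$ be the largest $\lambda$ such that $\lambda$ times every demand can be routed simultaneously within the capacities. The \emph{sparsity} of a set $U\subseteq V$ is
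\[
  \frac{c(\delta^+(U))}{\pi(U)\,\pi(V\setminus U)},
\]
where $\delta^+(U)$ is the set of edges leaving $U$. Let $\phi^*$ be the minimum sparsity. Every cut limits the flow, so $\lambda^*\le\phi^*$. The ratio $\phi^*/\lambda^*$ is the \emph{flow-cut gap}.

Leighton and Rao \cite{LR99} showed that the gap for uniform demands is $O(\log n)$ in both undirected and directed graphs, and that expanders attain this bound. Klein, Plotkin and Rao \cite{KPR93} then showed that in \emph{undirected} $K_h$-minor-free graphs the gap depends only on $h$. The optimal dependence, $\Theta(\log h)$, was established recently by Conroy and Filtser \cite{CF25}.

Whether the Klein--Plotkin--Rao theorem holds for \emph{directed} graphs has remained open, even in the planar case. Salmasi, Sidiropoulos and Sridhar \cite{SSS19} obtained a constant gap for uniform demands in two minor-closed families: series-parallel digraphs and digraphs of bounded pathwidth. Kawarabayashi and Sidiropoulos \cite{KS21} obtained $O(\log^2 n)$ for uniform demands and $O(\log^3 n)$ for general demands in planar digraphs, and they asked for an extension to minor-free digraphs. To our knowledge, the best bound for uniform demands in planar digraphs is still the $O(\log n)$ of \cite{LR99}, which makes no use of planarity. We answer the question for all minor-closed families, with the optimal dependence on the minor.

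\begin{theorem}
\label{thm:main}
In every $K_h$-minor-free digraph with product demands, $\phi^*\le O(\log h)\,\lambda^*$. A cut of sparsity $O(\log h)\,\lambda^*$ can be found in deterministic polynomial time.
\end{theorem}

Thus the gap is $O(1)$ in planar digraphs, and it is $O(\log(w+2))$ in digraphs of treewidth $w$ or genus $w$. Bidirected expanders on fewer than $h$ vertices show that $O(\log h)$ cannot be improved. The degree of the polynomial in the running time does not depend on $h$.

\begin{remark}[Vertex Capacities]
\label{rem:vertex}
Theorem~\ref{thm:main} also holds when the capacities are on the vertices; we define and prove this version in Section~\ref{sec:main-proof}. It needs its own argument, because splitting each vertex into an edge can create large minors. It yields an $O(\log h)$ bicriteria approximation for balanced directed vertex separators (Corollary~\ref{cor:balanced}).
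\end{remark}

The undirected theorem is usually deduced from a low-diameter decomposition with constant loss. In a digraph with edge lengths $\ell$, a \emph{low-diameter decomposition} with diameter $\Delta$ and \emph{loss} $\beta$ is a random edge set $F$ with two properties. First, $\Pr[e\in F]\le\beta\,\ell(e)/\Delta$ for every edge $e$. Second, whenever $u$ and $v$ lie in the same strong component of $G-F$, the distance from $u$ to $v$ in $G$ is at most $\Delta$. Our second result shows that this part of the undirected theory does not carry over.

\begin{restatable}{theorem}{lowerbound}
\label{thm:lower}
For infinitely many $n$, there are an $n$-vertex digraph of treewidth at most $4$, with edge lengths in $\{0,1\}$, and a number $\Delta>0$ such that every low-diameter decomposition with diameter $\Delta$ has loss $\Omega(\log n/\log\log n)$.
\end{restatable}

\subsection{Technical Overview and Outline}
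\label{sec:overview}

The dual of the flow problem assigns lengths to the edges, and these define an asymmetric distance $d$. Normalize $\pi$ to have total weight $1$. It is well known that two structures can be rounded to a sparse cut. One is a pair of sets of constant weight that are far apart. The other is a set of constant weight whose vertices are close to each other in \emph{both} directions. The difficulty in digraphs is that closeness in one direction says nothing about the other direction. For example, a vertex can reach the whole graph at no cost and still be far from everything on the way back.

To obtain closeness in both directions we use the main idea of Chekuri and Jain \cite{CJ24}. They show that any solution to Directed Steiner Forest in a planar digraph contains a \emph{junction}, a vertex through which many terminal pairs connect cheaply. Their proof has three stages. It confines the relevant paths to a few layers, it meets many of them with a separator made of a few dipaths, and it finds the junction on one of these dipaths. The first two stages use tools of Thorup \cite{Tho04}. The third records, for each terminal, only the first vertex of the dipath that it reaches or the last vertex that reaches it. We use the following metric version of a junction.

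\begin{definition}[Junction and Split]
\label{def:junction}
Let $\gamma, L>0$. A vertex $z$ is a \emph{$(\gamma,L)$-junction} if the sets $\{u: d(u,z)\le 2L\}$ and $\{v: d(z,v)\le 2L\}$ both have weight at least $\gamma$. A pair $(A,B)$ of vertex sets is a \emph{$(\gamma,L)$-split} if $d(A,B)>L$, one of the two sets has weight at least $\gamma$, and the other has weight at least $1/4$.
\end{definition}

Our main technical result, proved in Section~\ref{sec:existence}, is that one of the two always exists.

\begin{restatable}{theorem}{existence}
\label{thm:existence}
Let $G$ be a $K_h$-minor-free digraph with edge lengths, let $\pi$ be a weighting, and let $\gamma=1/(1040h^3)$. For every $L>0$, we can find a $(\gamma,L)$-junction or a $(\gamma,L)$-split in polynomial time.
\end{restatable}

Call a dipath \emph{short} if its length is at most $L$. Thorup's separators need planarity, and we replace them by a weaker object: $O(h^3)$ short dipaths whose removal leaves no set that has weight more than $1/2$ and is spanned by $O(h)$ layers of short dipaths. The one-path stage shows that each of these dipaths either contains a junction or becomes irrelevant once we discard weight $2\gamma$. If there is no junction, we may therefore delete the separator. We then apply layering $h$ times, as in \cite{KPR93}, to what remains. This must produce a split, since otherwise it produces a $K_h$ minor.

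Two features of this argument matter. It is not recursive, so it never pays a factor of $\log n$. Also, $h$ affects only the weight $\gamma$, and the distances $L$ and $2L$ stay within a constant factor of each other. Region growing can then raise the weight from $\gamma$ to a constant at a cost of $\log(1/\gamma)=O(\log h)$ in distance. In Section~\ref{sec:potential} we use this to prove the following directed analogue of the average-distortion line embeddings of Rabinovich \cite{Rab03}.

\begin{restatable}{theorem}{embedding}
\label{thm:embedding}
Let $G$ be a strongly connected $K_h$-minor-free digraph with edge lengths, let $\pi$ be a weighting, and let $\alpha=768(12+3\log_2h)$. In polynomial time we can find $f:V\to\mathbb{R}$ such that $f(v)-f(u)\le d(u,v)$ for all $u,v\in V$, and
\[
  \sum_{u,v}\pi(u)\pi(v)\,\bigl(f(v)-f(u)\bigr)^+\;\ge\;\frac1\alpha\sum_{u,v}\pi(u)\pi(v)\,d(u,v).
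\]
\end{restatable}

A level set of $f$ gives the cut in Theorem~\ref{thm:main}; see Section~\ref{sec:main-proof}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read independently.

\subsection{Related Work}
\label{sec:related}

\mypara{Undirected graphs:} The bound of \cite{KPR93} is $O(h^3)$. It was improved to $O(h^2)$ \cite{FT03}, then to $O(h)$ \cite{AGGNT19}, and finally to $O(\log h)$ \cite{CF25}. Each of these papers constructs a low-diameter decomposition. Feige, Hajiaghayi and Lee \cite{FHL08} used line embeddings to handle vertex capacities, and our rounding for that case follows theirs.

\mypara{General digraphs:} For arbitrary demands the gap is polynomial in $n$ \cite{CK09}; see \cite{AAC07,BS26} for upper bounds. For uniform demands, semidefinite programming gives an $O(\sqrt{\log n})$-approximation to the sparsest cut \cite{ACMM05}, but this does not bound the flow-cut gap. The gap for product demands enters the well-linked decompositions used for routing symmetric demands \cite{CE15,CEP18}. Every digraph has low-diameter decompositions with loss $O(\log n\log\log n)$ \cite{Sey95,BFHL25}. Theorem~\ref{thm:lower} shows that constant treewidth can save at most an $O((\log\log n)^2)$ factor over this bound.

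\mypara{Structured digraphs:} The results of \cite{MSS16,SSS19,KS21} use random \emph{quasipartitions}, which are a stronger form of low-diameter decomposition. Chekuri and Jain \cite{CJ26} extended the planar bounds for general demands to vertex capacities. An and Filtser \cite{AF26} study directed decompositions of structured digraphs, and they prove a gap of $O(w\log n)$ for general demands at treewidth $w$. In several of these papers a cut is an arbitrary edge set, and its sparsity is its capacity divided by the demand that it disconnects. Theorem~\ref{thm:main} bounds that gap as well, since $\delta^+(U)$ disconnects all pairs in $U\times(V\setminus U)$.

\mypara{Separators made of paths:} Abraham and Gavoille \cite{AG06} extended shortest-path separators to undirected minor-free graphs by means of the Robertson--Seymour structure theorem, which we do not use. Section~\ref{sec:separator} instead grows a clique minor from shortest paths, a method that goes back to \cite{And86,AST90} and was developed in \cite{AGGNT19}. The fact that only a few pieces of each such path lie near a given vertex was used by van den Heuvel et al.\ \cite{HOQRS17} to bound generalized coloring numbers. The sets that we hit form a shallow bramble, a notion studied in \cite{Bou25}. Section~\ref{sec:layering} runs the argument of \cite{KPR93} on chains of dipaths; Lee \cite{Lee17} studied such a variant for region intersection graphs.

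\subsection{Definitions and Notation}

A digraph is \emph{$K_h$-minor-free} if its underlying undirected graph is, and we assume $h\ge2$. The terms \emph{connected}, \emph{component}, \emph{adjacent}, \emph{neighbor} and \emph{treewidth} also refer to the underlying graph. We say \emph{strong component} when directions matter.

Edge lengths are non-negative. We write $d(u,v)$ for the length of a shortest dipath from $u$ to $v$, and we set $d(A,B)=\min_{a\in A,b\in B}d(a,b)$. A single vertex is a dipath of length $0$. For vertices $u,v$ of a dipath $Q$, we write $u<_Qv$ if $u$ comes before $v$, and we use $\le_Q$ and $\ge_Q$ accordingly. A \emph{weighting} is a function $\pi:V\to\mathbb{R}_{\ge0}$ with $\pi(V)=1$, and $\pi(A)$ is the \emph{weight} of $A$. We write $a^+=\max\{a,0\}$.

Our algorithms are described for a given $h$. If $h$ is unknown, one can try each $h\le n+1$, abandon any run that fails, and keep the best cut.

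\section{Existence of a junction or a split}
\label{sec:existence}

In this section we prove the following theorem from the introduction.

\existence*

Fix $L$, and recall that a dipath is short if its length is at most $L$. We first delete all edges longer than $L$. This preserves the short dipaths and does not decrease any distance, so a junction or split of the new graph is also one of $G$. From now on, \emph{every edge is short}.

\begin{definition}[Chains]
Let $D\subseteq V$. A \emph{chain of size $q$} in $D$ from $u$ to $v$ consists of vertices $u=w_0,\dots,w_q=v$ and short dipaths $P_1,\dots,P_q$ in $G[D]$. The ends of $P_j$ are $w_{j-1}$ and $w_j$, \emph{in either order}. We let $\rho_D(u,v)$ be the minimum size of such a chain, and we set $\ball_D(u,r)=\{v\in D:\rho_D(u,v)\le r\}$.
\end{definition}

The function $\rho_D$ is symmetric and satisfies the triangle inequality. It is finite exactly on pairs in the same component of $G[D]$, and it can only increase when $D$ shrinks. Minimum chains can be computed by breadth-first search in the graph that joins the two ends of each short dipath of $G[D]$. The balls around $u$ play the role of the first few layers of Thorup's layering.

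\begin{claim}
\label{claim:chains}
The following hold for every $D\subseteq V$.
\begin{enumerate}
\item[(a)] If we walk along a chain of size $q$ and stop at any vertex, the part traversed is a chain of size at most $q$. Two vertices on a short dipath of $G[D]$ have $\rho_D$-distance at most $1$.
\item[(b)] If $W=\ball_D(u,r)$, then $\rho_W(u,v)\le r$ for all $v\in W$. In particular, $W$ is connected.
\item[(c)] In a minimum chain $P_1,\dots,P_q$ in $D$ that starts at $u$, every vertex $x$ of $P_j$ has $\rho_D(u,x)\in\{j-1,j\}$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) holds because a subpath of a short dipath is short. By (a), a chain of size at most $r$ that starts at $u$ stays inside $W$, which gives (b). For (c), part (a) gives $\rho_D(u,x)\le j$ and $\rho_D(x,w_j)\le1$, and minimality gives $\rho_D(u,w_j)=j$.
\end{proof}

We call a pair of sets $(T,D)$ \emph{closed} if $T\subseteq D$ and every short dipath with both ends in $T$ lies in $G[D]$. The proof has three stages, one for each of the lemmas below. The first says that, unless there is a split, most of the weight lies within $O(h)$ layers of a single vertex.

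\begin{restatable}{lemma}{layering}
\label{lem:layering}
Let $(T,D)$ be a closed pair with $\pi(T)\ge9/10$. In polynomial time we can find a $(\frac1{30h},L)$-split, or a vertex $u\in D$ with $\pi(\ball_D(u,6h+5))>1/2$.
\end{restatable}

The second says that a few short dipaths destroy all such balls.

\begin{restatable}{lemma}{separator}
\label{lem:separator}
For every integer $R\ge1$, we can find in polynomial time a set $\calS$ of at most $h^2(6R+2)$ short dipaths with the following property. If $D$ is the set of vertices that lie on no dipath of $\calS$, then $\pi(\ball_D(u,R))\le1/2$ for all $u\in D$.
\end{restatable}

The third deals with these dipaths one at a time.

\begin{restatable}{lemma}{onepath}
\label{lem:one-path}
Let $Q$ be a short dipath and let $\gamma>0$. In polynomial time we can find a $(\gamma,L)$-junction on $Q$, or a set $Z_Q$ of weight less than $2\gamma$ that contains an end of every short dipath meeting $Q$.
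\end{restatable}

\begin{proof}[Reduction from Theorem~\ref{thm:existence} to the three lemmas]
Apply Lemma~\ref{lem:separator} with $R=6h+5$ to obtain $\calS$ and $D$. Then $|\calS|\le h^2(36h+32)\le52h^3$. Apply Lemma~\ref{lem:one-path} to each $Q\in\calS$, with $\gamma=1/(1040h^3)$. If this finds a junction, we are done.

Otherwise, let $T=V\setminus\bigcup_{Q\in\calS}Z_Q$. Then $\pi(T)\ge1-2\gamma\cdot52h^3=9/10$. A short dipath with both ends in $T$ meets no dipath of $\calS$, so it lies in $G[D]$. Applied to single-vertex dipaths, this also shows that $T\subseteq D$. Hence $(T,D)$ is closed, and Lemma~\ref{lem:layering} applies. Its second outcome is excluded by the choice of $\calS$. It therefore returns a $(\frac1{30h},L)$-split, which is also a $(\gamma,L)$-split.
\end{proof}

\subsection{Reduction to a Bounded Number of Layers}
\label{sec:layering}

We begin with the first of the three lemmas.

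\layering*

Let $\eta=1/(30h)$. We use the following test repeatedly.

\begin{claim}
\label{claim:test}
Let $(T',D')$ be closed. Let $A,B\subseteq T'$ satisfy $\rho_{D'}(a,b)\ge2$ for all $a\in A$ and $b\in B$. If $\pi(A)\ge\eta$ and $\pi(B)\ge1/4$, then $(A,B)$ is an $(\eta,L)$-split.
\end{claim}
\begin{proof}
A short dipath from $a\in A$ to $b\in B$ would lie in $G[D']$, and so it would give $\rho_{D'}(a,b)\le1$.
\end{proof}

Whenever the test yields a split, we return it. We may therefore assume that every application below with $\pi(B)\ge1/4$ has $\pi(A)<\eta$.

Starting from $(T_0,D_0)=(T,D)$, we construct closed pairs $(T_i,D_i)$ for $i=1,\dots,h$ such that
\[
  T_i\subseteq T_{i-1},\qquad D_i\subseteq D_{i-1},\qquad \pi(T_i)\ge\tfrac9{10}-3i\eta\ge\tfrac45 .
\]
Round $i$ has three steps.

\mypara{Choosing a root.} Suppose that every component of $G[D_{i-1}]$ meets $T_{i-1}$ in weight less than $1/4$. Then some union of components meets $T_{i-1}$ in weight between $1/4$ and $1/2$. The rest of $T_{i-1}$ has weight at least $3/10$, and Claim~\ref{claim:test} gives a split. So we may assume that some component $C$ has $\pi(T_{i-1}\cap C)\ge1/4$. The test then gives $\pi(T_{i-1}\setminus C)<\eta$, and hence $\pi(T_{i-1}\cap C)\ge1/2$. Pick any $r_i\in C$, and define the \emph{level} of a vertex by $\lambda_i(v)=\rho_{D_{i-1}}(r_i,v)$.

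\mypara{Keeping three layers.} Let $m_i$ be a weighted median of $\lambda_i$ on $T_{i-1}\cap C$. Within $T_{i-1}\cap C$, the vertices of level at least $m_i$ have weight at least $1/4$. By the test, those of level at most $m_i-2$ have weight less than $\eta$. Symmetrically, those of level at least $m_i+2$ have weight less than $\eta$. Set
\[
  T_i=\{v\in T_{i-1}\cap C: |\lambda_i(v)-m_i|\le1\}.
\]
Then $\pi(T_i)\ge\pi(T_{i-1})-3\eta$.

\mypara{Removing the inner layers.} If $m_i\le3i$, then $T_i\subseteq\ball_D(r_i,6h+5)$, and we return $u=r_i$. Otherwise, define the \emph{core}
\[
  K_i=\ball_{D_{i-1}}(r_i,\,m_i-3i-1),
\]
and let $D_i=D_{i-1}\setminus K_i$. A short dipath with both ends in $T_i$ lies in $G[D_{i-1}]$. By Claim~\ref{claim:chains}(a), all its vertices have level at least $m_i-2$, so it avoids $K_i$. Thus $(T_i,D_i)$ is closed.

\medskip
Suppose that all $h$ rounds are completed. The cores $K_1,\dots,K_h$ are nonempty, connected, pairwise disjoint, and disjoint from $D_h$. The next claim shows that later cores do not cut $T_h$ off from earlier ones.

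\begin{claim}
\label{claim:teeth}
For every $v\in T_h$ and $1\le i\le h$, there is a chain in $D_h$ of size at most $3i+2$ from $v$ to a neighbor of $K_i$.
\end{claim}
\begin{proof}
Since $\lambda_i(v)\le m_i+1$, there is a chain in $D_{i-1}$ of size at most $3i+2$ from $v$ to a vertex of $K_i$. Stop just before the first vertex of $K_i$. The result is a chain in $D_i$ that ends at a neighbor of $K_i$.

We show by induction that this chain lies in $D_j$ for all $j\ge i$. Let $j>i$, and suppose that it lies in $D_{j-1}$. Every vertex $x$ on it satisfies
\[
  \lambda_j(x)\;\ge\;\lambda_j(v)-(3i+2)\;\ge\;m_j-3(i+1)\;\ge\;m_j-3j .
\]
So the chain avoids $K_j$ and lies in $D_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layering}]
It remains to treat the case in which all $h$ rounds are completed. For $v\in T_h$, let $Y_v$ be the set of vertices on the $h$ chains given by Claim~\ref{claim:teeth}. This set is connected, disjoint from every core, adjacent to every core, and contained in $\ball_D(v,3h+2)$.

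Take a maximal set $M\subseteq T_h$ such that the sets $Y_u$, $u\in M$, are pairwise disjoint. If $|M|\ge h$, these sets and the cores form a $K_{h,h}$ minor, and contracting a perfect matching gives a $K_h$ minor. Hence $|M|<h$.

By maximality, each $Y_v$ meets $Y_u$ for some $u\in M$, so the balls $\ball_D(u,6h+4)$, $u\in M$, cover $T_h$. Therefore, for some $u\in M$, the set $A=T\cap\ball_D(u,6h+4)$ has weight at least $4/(5h)\ge\eta$. Let $B=T\setminus\ball_D(u,6h+5)$. If $\pi(B)\ge1/4$, then Claim~\ref{claim:test} applied to $(T,D)$ gives a split. Otherwise, $\pi(\ball_D(u,6h+5))>9/10-1/4>1/2$.
\end{proof}

\subsection{A Separator of Few Short Dipaths}
\label{sec:separator}

We turn to the second lemma.

\separator*

Call a set $W$ \emph{heavy} if $\pi(W)>1/2$ and $W$ has a \emph{center}, that is, a vertex $w$ with $\rho_W(w,v)\le R$ for all $v\in W$. Heavy sets are connected, and any two of them intersect. By Claim~\ref{claim:chains}(b), a set $C$ contains a heavy set if and only if $\pi(\ball_C(u,R))>1/2$ for some $u\in C$. This can be tested in polynomial time. It also shows that it suffices to find $\calS$ such that every heavy set meets a dipath of $\calS$. If there is no heavy set, we take $\calS=\emptyset$.

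We maintain a connected set $C$ that contains a heavy set, together with a family $\calX$ of connected sets. They satisfy the following invariants.
\begin{enumerate}
\item[(I1)] The sets in $\calX\cup\{C\}$ are pairwise disjoint and pairwise adjacent.
\item[(I2)] Every vertex outside $C$ that has a neighbor in $C$ lies in a member of $\calX$.
\item[(I3)] Each $X\in\calX$ has a \emph{domain} $C_X\supseteq C\cup X$ and a \emph{root} $r_X$. The set $X$ consists of $r_X$ and the vertices of at most $h-2$ minimum chains in $C_X$ that start at $r_X$.
\end{enumerate}
Since $G$ has no $K_h$ minor, (I1) implies $|\calX|\le h-2$. Initially $\calX=\emptyset$, and $C$ is the component of $G$ that contains the heavy sets.

In each step we pick a vertex $r\in C$. For each $X\in\calX$, we take a minimum chain in $C$ from $r$ to some vertex of $C$ adjacent to $X$. Let $Y$ consist of $r$ and the vertices of these chains, and give $Y$ the domain $C_Y=C$ and the root $r_Y=r$. If some component $C'$ of $G[C\setminus Y]$ contains a heavy set, we replace $C$ by $C'$, and we replace $\calX$ by the members of $\calX\cup\{Y\}$ that are adjacent to $C'$. This preserves (I1)--(I3) and shrinks $C$. If there is no such component, we stop.

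Consider the final step, and let $\calX^+=\calX\cup\{Y\}$. Fix a heavy set $W_0\subseteq C$ with center $w_0$. For $X\in\calX^+$, define $\lambda_X(v)=\rho_{C_X}(r_X,v)$. The chains that make up $X$ can be long, but only a small part of each one matters.

\begin{claim}
\label{claim:near}
Every heavy set $W$ contains a vertex $x$ of some $X\in\calX^+$ with $|\lambda_X(x)-\lambda_X(w_0)|\le3R$.
\end{claim}
\begin{proof}
Let $w\in W\cap W_0$, so that $w\in C$. Suppose that $W$ avoids every member of $\calX^+$. Since $W$ is connected, (I2) implies that it lies in a component of $G[C\setminus Y]$. This contradicts the stopping rule.

Hence there is a chain in $W$ of size at most $2R$, through the center of $W$, from $w$ to a member of $\calX^+$. Stop at its first vertex $x$ that lies in a member of $\calX^+$, say $x\in X$. By (I2), all earlier vertices lie in $C$. The truncated chain therefore lies in $C\cup X\subseteq C_X$. Since also $W_0\subseteq C_X$, we get $\rho_{C_X}(w_0,x)\le R+2R$. The claim follows from the triangle inequality.
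\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separator}]
For each $X\in\calX^+$, put the single-vertex dipath $r_X$ into $\calS$. For each chain $P_1,\dots,P_q$ that defines $X$, also put into $\calS$ every $P_j$ with
\[
  \lambda_X(w_0)-3R\;\le\;j\;\le\;\lambda_X(w_0)+3R+1 .
\]
Then $|\calS|\le(h-1)\bigl((h-2)(6R+2)+1\bigr)\le h^2(6R+2)$.

Let $W$ be heavy, and take $x$ and $X$ from Claim~\ref{claim:near}. Either $x=r_X$, or $x$ lies on a dipath $P_j$ of one of the chains of $X$. In the latter case $j\in\{\lambda_X(x),\lambda_X(x)+1\}$ by Claim~\ref{claim:chains}(c), so $P_j\in\calS$. In both cases $W$ meets a dipath of $\calS$.
\end{proof}

\subsection{One-Path Setting}
\label{sec:one-path}

It remains to prove the third lemma.

\onepath*

As in \cite{CJ24}, we summarize how a vertex $v$ interacts with $Q$ by two positions. Let $a(v)$ be the first vertex $q$ of $Q$ with $d(v,q)\le L$, and let $b(v)$ be the last vertex $q$ of $Q$ with $d(q,v)\le L$. Either one may be undefined, in which case any comparison involving it is false. If a short dipath from $u$ to $v$ meets $Q$ at $w$, then
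\begin{equation}
\label{eq:interval}
  a(u)\le_Qw\le_Qb(v).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:one-path}]
Suppose that the vertices $u$ for which $a(u)$ is defined have total weight less than $\gamma$. By \eqref{eq:interval}, we can take them as $Z_Q$.

Otherwise, let $z$ be the first vertex of $Q$ such that $A=\{u:a(u)\le_Qz\}$ has weight at least $\gamma$. Let $B=\{v:b(v)\ge_Qz\}$. A vertex $u\in A$ can travel to $a(u)$ and then along $Q$ to $z$, so $d(u,z)\le2L$. Likewise, $d(z,v)\le2L$ for all $v\in B$. If $\pi(B)\ge\gamma$, then $z$ is a $(\gamma,L)$-junction.

If $\pi(B)<\gamma$, let $Z_Q=\{u:a(u)<_Qz\}\cup B$. The first of these two sets has weight less than $\gamma$ by the choice of $z$, so $\pi(Z_Q)<2\gamma$. Consider a short dipath from $u$ to $v$ that meets $Q$ at $w$. By \eqref{eq:interval}, if $w<_Qz$ then $u\in Z_Q$, and if $w\ge_Qz$ then $v\in Z_Q$.
\end{proof}

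\section{Finding a good potential}
\label{sec:potential}

We now use junctions and splits to construct the embedding.

\embedding*

We call $f$ a \emph{potential} if $f(v)-f(u)\le d(u,v)$ for all $u,v$. Write
\[
  \val(f)=\sum_{u,v}\pi(u)\pi(v)\bigl(f(v)-f(u)\bigr)^+
  \qquad\text{and}\qquad
  \bar d=\sum_{u,v}\pi(u)\pi(v)\,d(u,v).
\]
For every nonempty set $A$, the functions $d(A,\cdot)$ and $-d(\cdot,A)$ are potentials. If $\bar d=0$, we take $f=0$. Otherwise, set
\[
  L=\frac{\bar d}{12},\qquad \gamma=\frac1{1040h^3},\qquad J=\Bigl\lceil\log_2\frac1\gamma\Bigr\rceil\le12+3\log_2h,\qquad \theta=\frac LJ .
\]
For a vertex $z$, let $N(z)=\{v:d(v,z)\le3L\text{ and }d(z,v)\le3L\}$. We say that $z$ is \emph{central} if $\pi(N(z))\ge1/4$. The case in which a central vertex exists is standard \cite{LR99}.

\begin{claim}
\label{claim:central}
If $z$ is central, then $d(z,\cdot)$ or $-d(\cdot,z)$ has value at least $\bar d/16$.
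\end{claim}
\begin{proof}
By the triangle inequality, $\bar d\le\sum_u\pi(u)d(u,z)+\sum_v\pi(v)d(z,v)$. Suppose that the second sum is at least $\bar d/2$, and let $f=d(z,\cdot)$. Keeping only the terms with $u\in N(z)$, we get
\[
  \val(f)\ge\pi(N(z))\sum_v\pi(v)\bigl(d(z,v)-3L\bigr)\ge\frac14\Bigl(\frac{\bar d}2-\frac{\bar d}4\Bigr)=\frac{\bar d}{16}.
\]
If the first sum is at least $\bar d/2$, the symmetric argument applies to $-d(\cdot,z)$.
\end{proof}

From now on, assume that no vertex is central. Then a junction also yields a split.

\begin{claim}
\label{claim:split}
Let $W\subseteq V$ have $\pi(W)\ge1/2$. We can find $A,B\subseteq W$ with $d(A,B)>L$, such that one of them has weight at least $\gamma\pi(W)$ and the other has weight at least $\pi(W)/4$.
\end{claim}
\begin{proof}
Let $\pi_W$ be the weighting that equals $\pi/\pi(W)$ on $W$ and $0$ elsewhere. Apply Theorem~\ref{thm:existence} to $G$ and $\pi_W$. If it returns a split, intersect both sets with $W$.

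Suppose that it returns a junction $z$. Since $z$ is not central, $\pi_W(N(z))<1/2$. Hence one of the sets $\{v\in W:d(z,v)>3L\}$ and $\{u\in W:d(u,z)>3L\}$ has $\pi_W$-weight at least $1/4$. If the first does, take it as $B$, and let $A=\{v\in W:d(z,v)\le2L\}$. If the second does, take it as $A$, and let $B=\{u\in W:d(u,z)\le2L\}$. In both cases the other set has $\pi_W$-weight at least $\gamma$, and the triangle inequality gives $d(A,B)>L$.
\end{proof}

The smaller side of this split may have weight only $\Theta(\gamma)$. We grow it until it is comparable in weight to its own neighborhood. This is the only step in which the bound loses a factor that depends on $h$.

\begin{claim}
\label{claim:grow}
Let $W\subseteq V$ have $\pi(W)\ge1/2$. We can find sets $X\subseteq X'\subseteq W$ such that
\begin{enumerate}
\item[(a)] $0<\pi(X')\le2\pi(X)$ and $\pi(W\setminus X')\ge\pi(W)/4$, and
\item[(b)] $d(X,W\setminus X')>\theta$ or $d(W\setminus X',X)>\theta$.
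\end{enumerate}
\end{claim}
\begin{proof}
Take $A$ and $B$ from Claim~\ref{claim:split}. Suppose that $\pi(A)\ge\gamma\pi(W)$ and $\pi(B)\ge\pi(W)/4$. For $0\le j\le J$, let $A_j=\{v\in W:d(A,v)\le j\theta\}$. If $\pi(A_{j+1})>2\pi(A_j)$ for all $j<J$, then $\pi(A_J)>2^J\gamma\pi(W)\ge\pi(W)$, which is impossible. So $\pi(A_{j+1})\le2\pi(A_j)$ for some $j<J$.

Set $X=A_j$ and $X'=A_{j+1}$. Since $J\theta=L<d(A,B)$, the set $X'$ avoids $B$, and (a) follows. The triangle inequality gives $d(X,W\setminus X')>\theta$.

If the roles of $A$ and $B$ are reversed, we grow the sets $\{u\in W:d(u,B)\le j\theta\}$ instead, and we obtain the second alternative in (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
If there is a central vertex, use Claim~\ref{claim:central}. Otherwise, start with $W=V$ and $X^+=X^-=\emptyset$. While $\pi(W)\ge1/2$, apply Claim~\ref{claim:grow} to $W$. Add $X$ to $X^+$ if the first alternative in (b) holds, and add it to $X^-$ otherwise. Then remove $X'$ from $W$. There are at most $n$ iterations.

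At the end, (a) gives $1/8\le\pi(W)<1/2$ and $\pi(X^+)+\pi(X^-)\ge(1-\pi(W))/2>1/4$. Hence $X^+$ or $X^-$ has weight at least $1/8$. Since $W$ only shrinks, (b) gives $d(X^+,W)>\theta$ and $d(W,X^-)>\theta$. We thus have sets $A^*$ and $B^*$, each of weight at least $1/8$, with $d(A^*,B^*)>\theta$. The potential $f=d(A^*,\cdot)$ satisfies
\[
  \val(f)\ge\pi(A^*)\,\pi(B^*)\,\theta\ge\frac\theta{64}=\frac{\bar d}{768J}\ge\frac{\bar d}\alpha. \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main-proof}

The main theorem now follows by applying Theorem~\ref{thm:embedding} to an optimal dual solution and choosing a threshold.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scaling $\pi$ does not change the gap, so assume $\pi(V)=1$. If some vertex of positive weight cannot reach another such vertex, the set that it reaches has sparsity $0$. Otherwise, all the weight lies in one strong component $C$, and so does every flow path. A set $U\subseteq C$ extends to $G$ with the same sparsity, by adding all vertices outside $C$ that are reachable from $C$. Hence we may assume that $G$ is strongly connected.

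By LP duality, $\lambda^*$ is the optimum of the following program, where $d_\ell$ is the distance defined by $\ell$:
\[
  \min\ \sum_{e\in E}c(e)\ell(e)\qquad\text{s.t.}\qquad\sum_{u,v}\pi(u)\pi(v)\,d_\ell(u,v)\ge1,\quad\ell\ge0 .
\]
Compute an optimal $\ell$ in polynomial time, and let $f$ be given by Theorem~\ref{thm:embedding}. For $t\in\mathbb{R}$, let $U_t=\{v:f(v)\le t\}$. We have $u\in U_t$ and $v\notin U_t$ exactly when $f(u)\le t<f(v)$. Therefore
\begin{align*}
  \int c(\delta^+(U_t))\,dt&=\sum_{(u,v)\in E}c(u,v)\bigl(f(v)-f(u)\bigr)^+\le\lambda^*,\\
  \int\pi(U_t)\,\pi(V\setminus U_t)\,dt&=\val(f)\ge\frac1\alpha .
\end{align*}
It follows that one of the at most $n-1$ nontrivial sets $U_t$ has sparsity at most $\alpha\lambda^*$.
\end{proof}

\mypara{Vertex capacities.} Now let $c:V\to\mathbb{R}_{\ge0}$. A flow path uses capacity at each of its vertices, including its ends, and the pair $(u,u)$ is routed on the single-vertex path. A \emph{vertex cut} is a partition $(A,S,B)$ of $V$ with no edge from $A$ to $B$. As in \cite{FHL08}, its sparsity is $c(S)/(\pi(A\cup S)\,\pi(B\cup S))$. Every dipath from $A\cup S$ to $B\cup S$ meets $S$, so each sparsity is at least the maximum concurrent flow $\lambda^*$.

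\begin{theorem}
\label{thm:vertex}
In a $K_h$-minor-free digraph with vertex capacities and product demands, we can find a vertex cut of sparsity at most $\alpha\lambda^*$ in polynomial time.
\end{theorem}
\begin{proof}
As before, we may assume that $\pi(V)=1$ and that $G$ is strongly connected. (To extend a cut of the strong component $C$, put the outside vertices reachable from $C$ into $A$ and the remaining outside vertices into $B$.) The dual program gives vertex lengths $x\ge0$ with $\sum_vc(v)x_v=\lambda^*$, under which the weighted average distance is at least $1$. Here the length of a path includes both of its ends.

Give each edge $(u,v)$ the length $(x_u+x_v)/2$, and let $d$ be the resulting distance. The $x$-distance from $u$ to $v$ equals $d(u,v)+(x_u+x_v)/2$. Hence $\bar d+\bar x\ge1$, where $\bar x=\sum_v\pi(v)x_v$. Take $f$ from Theorem~\ref{thm:embedding}, and define
\[
  A_t=\{v:f(v)+x_v/2<t\},\qquad B_t=\{v:f(v)-x_v/2>t\},\qquad S_t=V\setminus(A_t\cup B_t).
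\]
An edge from $u\in A_t$ to $v\in B_t$ would have $f(v)-f(u)>(x_u+x_v)/2$, which is impossible. So $(A_t,S_t,B_t)$ is a vertex cut. We have $\int c(S_t)\,dt=\lambda^*$, and
\[
  \int\pi(A_t\cup S_t)\,\pi(B_t\cup S_t)\,dt=\sum_{u,v}\pi(u)\pi(v)\Bigl(f(v)-f(u)+\frac{x_u+x_v}2\Bigr)^+\ge\val(f)+\frac{\bar x}2\ge\frac1\alpha .
\]
For the first inequality, keep only the ordered pairs with $f(v)\ge f(u)$; these include at least one of $(u,v)$ and $(v,u)$ for all $u,v$. Thus one of the $O(n)$ distinct cuts has sparsity at most $\alpha\lambda^*$.
\end{proof}

Repeatedly removing sparse cuts, as in \cite{LR99}, gives balanced separators. Separators of this kind are the building block of directed tree decompositions \cite{JRST01}.

\begin{corollary}
\label{cor:balanced}
Let $G$ be a $K_h$-minor-free digraph with vertex capacities and a weighting. Suppose that deleting some set $S^*$ of capacity $k$ leaves no strong component of weight more than $1/2$. Then we can find, in polynomial time, a set of capacity $O(k\log h)$ whose deletion leaves no strong component of weight more than $3/4$.
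\end{corollary}
\begin{proof}
While the current graph has a strong component $C$ with $\pi(C)>3/4$, apply Theorem~\ref{thm:vertex} to $G[C]$. Delete the set $S$ of the resulting cut $(A,S,B)$.

To bound $c(S)$, let $S'=S^*\cap C$. Add the strong components of $G[C]-S'$ to a set $A'$, in reverse topological order, until $\pi(A'\cup S')\ge1/8$. Let $B'$ be the union of the remaining components. Each component has weight at most $1/2$, so $\pi(B'\cup S')\ge1/8$. Thus $(A',S',B')$ is a vertex cut of $G[C]$ with sparsity at most $64k$. It follows that
\[
  c(S)\le64\alpha k\cdot\mu,\qquad\text{where }\mu=\min\{\pi(A\cup S),\pi(B\cup S)\}>0 .
\]
If there is another iteration, its component lies in $A$ or in $B$, so its weight is at most $\pi(C)-\mu$. Hence there are at most $n$ iterations, and the values of $\mu$ sum to at most $1/4+1$.
\end{proof}

\section{A lower bound for low-diameter decompositions}
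\label{sec:lower}

This section explains why we did not try to construct a decomposition with constant loss.

\lowerbound*

Fix an integer $m\ge3$. We define digraphs $H_0,H_1,\dots,H_m$, each with a \emph{source} $x$ and a \emph{sink} $y$. The graph $H_0$ is a single edge $(x,y)$ of length $1$. To build $H_j$, take $m$ disjoint copies of $H_{j-1}$, where copy $i$ has source $x_i$ and sink $y_i$. Add new vertices $x$ and $y$. For every $i$, add the following edges of length $0$, with indices taken modulo $m$:
\[
  (x,x_i),\qquad(y_i,y),\qquad(y_i,x_{i+1}).
\]
Call the edges of length $1$ \emph{red}. The graph $H_j$ has $m^j$ red edges and $2(m^{j+1}-1)/(m-1)\le3m^j$ vertices.

\begin{claim}
\label{claim:gadget}
For every $j$, the following hold in $H_j$.
\begin{enumerate}
\item[(a)] Every $x$-$y$ dipath contains a red edge. Each red edge is the only red edge of some $x$-$y$ dipath.
\item[(b)] Every directed cycle has length at least $m$.
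\item[(c)] There is a tree decomposition of width at most $4$ in which some bag contains both $x$ and $y$.
\end{enumerate}
\end{claim}
\begin{proof}
We use induction on $j$; the case $j=0$ is clear. A copy can be entered only at its source and left only at its sink. Every $x$-$y$ dipath therefore traverses some copy from source to sink, and every $x_i$-$y_i$ dipath in a copy extends to an $x$-$y$ dipath by two edges of length $0$. This gives (a).

A directed cycle avoids $x$ and $y$. Either it lies inside one copy, or it traverses all $m$ copies from source to sink. This gives (b), by induction and (a).

For (c), take a decomposition of width $2$ of the undirected cycle $x_1y_1x_2y_2\cdots x_my_m$, and add $x$ and $y$ to every bag. For each $i$, attach the decomposition of copy $i$ by joining two bags that contain both $x_i$ and $y_i$.
\end{proof}

\begin{claim}
\label{claim:survive}
Let $F$ be a set of red edges such that $H_j-F$ is acyclic. Then at most $(m-1)^j$ red edges lie outside $F$.
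\end{claim}
\begin{proof}
This is clear for $j=0$. For $j\ge1$, some copy has no source-sink dipath that avoids $F$; otherwise $H_j-F$ would have a directed cycle through all the copies. By Claim~\ref{claim:gadget}(a), $F$ contains every red edge of that copy. By induction, each of the other $m-1$ copies has at most $(m-1)^{j-1}$ red edges outside $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G=H_m$ and $\Delta=m-2$. Let $F$ be a low-diameter decomposition of $G$ with diameter $\Delta$ and loss $\beta$. With probability $1$, the set $F$ contains only red edges.

By Claim~\ref{claim:gadget}(b), every directed cycle contains a red edge, and every red edge $(u,v)$ has $d(v,u)\ge m-1>\Delta$. Hence $G-F$ is acyclic. Claim~\ref{claim:survive} now gives $|F|\ge m^m-(m-1)^m\ge(1-1/e)\,m^m$.

On the other hand, $\mathbb{E}|F|\le\beta m^m/\Delta$. Thus $\beta\ge(1-1/e)(m-2)$. Since $n\le3m^m$, this is $\Omega(\log n/\log\log n)$.
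\end{proof}

\section{Conclusion}
\label{sec:conclusion}

For product demands, minor-free digraphs have the same worst-case flow-cut gap as undirected minor-free graphs, up to a constant factor. For low-diameter decompositions they behave very differently. Two questions remain. The first is whether \emph{planar} digraphs have low-diameter decompositions with constant loss. The proof in Section~\ref{sec:lower} rests on a large integrality gap for feedback arc set, and in planar digraphs that relaxation is integral \cite{LY78}. A planar lower bound would therefore need a different idea. The second concerns demands of the form $\mu(u)\nu(v)$, with different weights on sources and sinks. Our argument uses a single weighting to combine the two sides of a junction, and it does not cover this case.

\end{document}
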